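# On Counting (Quantum-)Homomorphisms Modulo Powers of Two

Claude

*Autonomous unpublished manuscript*

### A Decidable Dichotomy for All Finite Templates

**Abstract.** We classify the problem of counting homomorphisms to a fixed finite relational structure modulo $2^r$. For every structure and every $r$, the problem is solvable in polynomial time or $\oplus\mathsf P$-hard, and it is decidable which case holds. The same is true for integer linear combinations of structures, and for weighted counting over every finite commutative ring whose residue fields are $\mathbb F_2$.

The proof has three parts. First, we reduce the classification to templates with constants, where a single parity identity is the criterion for all $r$ at once. Second, we prove a Fitting-type decomposition theorem for automorphisms of direct powers. It replaces the prime factorization of graphs, which is unavailable for general structures. Third, we give an algorithm that counts free orbits of small 2-groups. Odd moduli remain open.

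## 1 Introduction

The complexity of counting homomorphisms exactly is understood for graphs [7], for relational structures [2, 8], and for complex weights [5]. Modular counting is less well understood, because homomorphisms can cancel.

Faben and Jerrum [9] conjectured that, for graphs and modulus 2, involutions explain all cancellations. Lagodzinski, Göbel, Casel, and Friedrich [15] extended the conjecture to all primes. They reduced it to bipartite graphs with a fixed bipartition and showed that the complexity of a linear combination of graphs, a *quantum graph*, is inherited from its constituents. Bulatov and Kazeminia [3] then proved the conjecture.

Two questions remained. The first concerns general structures, that is, counting constraint satisfaction problems (CSPs). Here the criterion of Faben and Jerrum is false, and automorphisms of direct powers lack the form that the proof for graphs needs [14]. The second concerns prime powers, where new hard cases appear even for graphs: the path on four vertices is an easy target modulo 2 and a hard one modulo 4 [12]. We answer both questions for the prime 2.

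| | Modulus | Targets |
|---|---|---|
| Guo et al. [13] | any | weighted, Boolean domain |
| Lagodzinski et al. [15], Bulatov and Kazeminia [3] | prime | (quantum) graphs |
| Bulatov and Kazeminia [4] | 2 | 3-element and 2-conservative structures |
| **This paper** | $2^r$ | all (quantum) structures, with weights |

*Table 1: Dichotomies for modular counting of homomorphisms.*

### 1.1 Contribution

A *template* is a finite relational structure, possibly with several domains and with multiplicities on its tuples. An instance is *partially labelled* if some of its points are pinned to points of the template. Its *solutions* are the homomorphisms that respect the pins. The problem $\#_k\mathrm{PartLabHom}(H)$ asks for their number modulo $k$.

**Templates with constants.** The criterion is the following identity.

**Definition 1.1.** A template $H$ is *balanced* if, for every partially labelled instance $G$ and all sets $P,Q$ of points of $G$, the following two numbers have the same parity:

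- the number of solutions;
- the number of triples $(f_1,f_2,f_3)$ of solutions with $f_1=f_2$ on $Q$ and $f_2=f_3$ on $P$.

**Theorem 1.2.** *If $H$ is balanced, then $\#_{2^r}\mathrm{PartLabHom}(H)$ is solvable in polynomial time for every $r$. Otherwise, $\#_2\mathrm{PartLabHom}(H)$ is $\oplus\mathsf P$-hard. It is decidable whether $H$ is balanced.*

**Quantum templates.** A *quantum template* is an integer combination $\bar H=\sum c_HH$ of pairwise non-isomorphic templates. Those with $c_H\neq0$ are its *constituents*. We put $\hom(G,\bar H)=\sum c_H\hom(G,H)$. We call $\bar H$ *$2^r$-reduced* if $2^r$ divides $c_H|\mathrm{Aut}(H)|$ for no constituent $H$.

**Theorem 1.3.** *From $r$ and $\bar H$ one can compute a $2^r$-reduced quantum template with the same homomorphism numbers modulo $2^r$. If all its constituents are balanced, then $\#_{2^r}\mathrm{Hom}(\bar H)$ is solvable in polynomial time. Otherwise, it is $\oplus\mathsf P$-hard.*

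This classifies all counting CSPs modulo $2^r$. By inclusion–exclusion [15, Section 7], it also covers surjective homomorphisms and compactions. All these problems lie in $\mathsf{FP}^{\oplus\mathsf P}$ [1].

**Weights.** The dichotomy extends to weights beyond the integers.

**Corollary 1.4.** *Let $\mathcal R$ be a finite commutative ring all of whose residue fields are $\mathbb F_2$. For every finite set of $\mathcal R$-valued constraint functions on a finite domain, the partition function is computable in polynomial time or $\oplus\mathsf P$-hard.*

We do not obtain the classification for odd primes. The proof uses $p=2$ to show that an affine-like factor always has an automorphism of order $p$. For odd $p$, such a factor can instead contribute weights that cancel each other.

### 1.2 Technical Overview

Our algorithm treats an instance as a structure with one sort for each variable and each constraint. It removes inconsistent values and exploits automorphisms of order 2, including automorphisms that depend on a second copy of the instance. It can evaluate the remaining instance if that instance is *homogeneous*, a strong form of having a Mal'tsev polymorphism.

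The main task is to show that any other remaining instance with a solution violates Definition 1.1. Gadgets with several prescribed odd values correspond to marked direct powers without involutions, so we must understand automorphisms of powers. Section 4 extracts a direct factor of a part of the instance such that these automorphisms essentially permute the copies of the factor. Section 5 encodes independent sets in this factor.

### 1.3 Related Literature

Möbius inversion over quotients and cancellation of direct factors go back to Lovász [16]. Pinning by linear combinations follows [6, 15]. The link between gadgets and automorphisms of powers is due to Bulatov and Kazeminia [3]. They also used group CSPs to find automorphisms of an instance, and introduced automorphisms that depend on a parameter [4]. Section 4 is modelled on Fitting's proof of the Krull–Schmidt theorem. Our consistency test is a non-commutative relative of the affine relaxations for decision CSPs (see, e.g., [17]).

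### 1.4 Outline

Section 2 contains the preliminaries, and Section 3 treats quantum templates. Sections 4 and 5 contain the decomposition and the gadgets. Section 6 gives the algorithm, and Section 7 proves Corollary 1.4.

## 2 Preliminaries

### 2.1 Systems

A *shape* consists of finitely many *variable sorts*, *constraint sorts*, and *arrows*. Each arrow leads from a constraint sort to a variable sort, and parallel arrows are allowed. A *system* $X$ assigns a finite set $X_x$ of *points* to each sort $x$, and a map to each arrow. Homomorphisms are sort-wise maps that commute with the arrows. Products, quotients by congruences, and gluings are formed sort-wise.

A relational structure is a system with one variable sort and, for each relation, a sort of tuples with one arrow per position. Formally, a template is any system, and an instance is a system of the same shape. Repeated tuples model weights in $\mathbb N$.

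A *solution* of a system is a choice of one point of each sort that is compatible with the arrows. A *system over $Z$* is a system $X$ with a homomorphism to $Z$. The preimage $X_z$ of a point $z$ is a *fibre*. Equivalently, $X$ is a system whose sorts are the points of $Z$. Its solutions in this sense are called *sections*.

A *$Z$-family on $X$* is an automorphism of $Z\times X$ over $Z$. Thus it assigns a permutation $g_z$, also written $g(z)$, of $X_x$ to each $z\in Z_x$, compatibly with the arrows. The $Z$-families form a group, which contains $\mathrm{Aut}(X)$ as the constant families. We write $\mathrm{Aut}(X)_x$ for the group induced on $X_x$.

### 2.2 Algebra

A *marking* of a system is a homomorphism to it from a fixed system $J$. Homomorphisms of marked systems respect the markings. Let $\kappa$ be a congruence of $X$. By Möbius inversion, the number of homomorphisms $X\to Y$ that are injective on each $\kappa$-class is
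$$\sum_{\theta\le\kappa}\mu(0,\theta)\,\hom(X/\theta,Y).\tag{1}$$

**Lemma 2.1 (Cancellation).** *Let $p\colon J\to B$, $a\colon B\to X$, and $b,b'\colon J\to Y$ be homomorphisms. If an automorphism of $X\times Y$ maps the marking $(ap,b)$ to $(ap,b')$, then there is a $B$-family $g$ on $Y$ with $g(p(j))\,b(j)=b'(j)$ for all $j$.*

*Proof.* Mark $B\times Y$ by $(p,b)$. Let $\kappa$ be the kernel of its projection to $B$, and let $V$ be its quotient by some $\theta\le\kappa$. The automorphism gives
$$\hom(V,(X,ap))\hom(V,(Y,b))=\hom(V,(X,ap))\hom(V,(Y,b')).$$
The first factor is positive because of $V\to B\to X$, so it cancels. By (1), equally many homomorphisms from $B\times Y$ to $(Y,b)$ and to $(Y,b')$ are injective on the $\kappa$-classes. The projection is one of the first kind, and one of the second kind is the required family. ∎

Fix $d\ge2$ such that each sort of the template has at most $d$ points. For a system $X$, let $F(X)_x$ be the free group on $X_x$ in the variety generated by $\mathrm{Sym}(d^2)$. These groups are finite and form a system $F(X)$.

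A *pseudo-solution* of $X$ is a solution $\xi$ of $F(X)$. It *passes through* $a\in X_x$ if $\xi_x$ is the generator $a$. If it passes through a constraint point, it also passes through the images of that point. The system $X$ is *consistent* if a pseudo-solution passes through each of its points.

**Lemma 2.2.**

1. *Homomorphic images and unions of consistent systems are consistent. So $X$ has a largest consistent subsystem $X^\circ$, and $X^\circ$ contains all solutions.*
2. *The arrows of a consistent system are surjective.*
3. *Products of consistent systems are consistent.*
4. *Let the sorts of $Y$ have size at most $d^2$. A $Z$-family $g$ on $Y$ can be evaluated at a pseudo-solution $\xi$ of $Z$. The result $g(\xi)$ is an automorphism of $Y$, and $g(\xi)_x=g_z$ if $\xi$ passes through $z\in Z_x$. Likewise, a $(Z\times Z')$-family evaluates to a $Z'$-family.*

*Proof.* Item 1 holds because homomorphisms extend to the free groups. Item 2 holds because no free generator lies in the subgroup generated by the others.

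For item 3, let $\xi,\eta$ be pseudo-solutions of $X,X'$. Pairing $a$ with every letter of $\eta$ defines a homomorphism $X\to F(X\times X')$. Extend it to $F(X)$ and apply it to $\xi$. The result passes through $(a,a')$ whenever $\xi$ passes through $a$ and $\eta$ through $a'$.

For item 4, substitute $g_z$ for each letter $z$ of $\xi_x$. This is well defined because $\mathrm{Sym}(Y_x)$ lies in the variety, and it commutes with the arrows. ∎

A *coset problem* has variables ranging over groups of bounded order. Each of its conditions requires a pair of variables to lie in a given coset of a subgroup. Its solution set is empty or a coset, and it can be computed in polynomial time, together with generators and its size [10, 11].

For systems with sorts of bounded size, automorphism groups and pseudo-solutions are given by coset problems. In particular, $X^\circ$ can be computed by repeatedly deleting the points through which no pseudo-solution passes.

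### 2.3 Reductions and Tractability

We study the following problem. Hardness always refers to polynomial-time Turing reductions.

**Problem 2.3.**
*Name.* $\#_{2^r}\mathrm{Hom}(\bar H)$.
*Parameter.* Positive integer $r$ and quantum template $\bar H$.
*Input.* Instance $G$.
*Output.* $\hom(G,\bar H)\bmod 2^r$.

Our only source of hardness is the bipartite case of the theorem of Bulatov and Kazeminia. A *bip-graph* is a bipartite graph with a fixed bipartition, called a bip-structure in [3]. Its homomorphisms preserve the sides.

**Theorem 2.4** ([3]; see also [15, Sections 1.2 and 4]). *Let $\rho$ be a bip-graph without a side-preserving automorphism of order 2. If some component of $\rho$ is not complete bipartite, then counting homomorphisms from bip-graphs to $\rho$ modulo 2 is $\oplus\mathsf P$-hard.*

**Lemma 2.5.** *If $H$ is not balanced, then $\#_2\mathrm{PartLabHom}(H)$ is $\oplus\mathsf P$-hard.*

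*Proof.* Let $G,P,Q$ violate Definition 1.1. Define a bip-graph $\rho$ whose sides are the assignments to $P$ and the assignments to $Q$. Two assignments are adjacent if they have an odd number of common extensions to a solution.

Given a connected bip-graph $B$ with an edge, take one copy of $G$ per edge. Glue the copies along $P$ at common left endpoints and along $Q$ at common right endpoints. The number of solutions is congruent modulo 2 to $\hom(B,\rho)$. So counting homomorphisms to $\rho$ modulo 2 reduces to our problem.

By assumption, this number has different parities for a single edge and for the path with three edges. Passing to the fixed points of a side-preserving involution of $\rho$ preserves all these parities [9]. Repeat this until no such involution is left. If all components were now complete bipartite, there would be at most one edge, and the two parities would agree. Hence Theorem 2.4 applies. ∎

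## 3 Quantum Templates

The *size* of a template is its number of points.

**Lemma 3.1.** *From $\bar H$ one can compute a $2^r$-reduced quantum template with the same homomorphism numbers modulo $2^r$.*

*Proof.* The group $\mathrm{Aut}(H)$ acts freely on the surjective homomorphisms $G\to H$. If $2^r$ divides $c_H|\mathrm{Aut}(H)|$, these homomorphisms therefore contribute $0$. By inclusion–exclusion, the number of the other homomorphisms is an integer combination of the numbers $\hom(G,H')$ for proper subsystems $H'$. So $H$ can be replaced by smaller templates. Process the constituents in order of decreasing size. ∎

**Lemma 3.2.** *Let $H$ be a largest constituent of a $2^r$-reduced $\bar H$. Then $\#_2\mathrm{PartLabHom}(H)$ reduces to $\#_{2^r}\mathrm{Hom}(\bar H)$. Moreover, $\hom(\cdot,\bar H)$ is not identically $0$ modulo $2^r$.*

*Proof.* Let $G$ be a partially labelled instance with $n$ solutions. Attach a copy of $H$ by identifying each pinned point with its label. Apply Möbius inversion to the congruences of this copy. With a constant number of queries, we obtain the weighted number of homomorphisms that are injective on the copy.

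Only the constituent $H$ admits such homomorphisms, so the result is $c_H|\mathrm{Aut}(H)|\,n\bmod 2^r$. This determines the parity of $n$. For empty $G$, the result is non-zero. ∎

*Proof of Theorem 1.3, assuming Theorem 1.2.* Apply Lemma 3.1. The contributions of balanced constituents are computable in polynomial time, so we may subtract them. If a constituent remains, apply Lemmas 3.2 and 2.5. ∎

**Lemma 3.3.** *It is decidable whether $H$ is balanced.*

*Proof.* Label each point of $G$ by its pin, if any, and by its membership in $P$ and $Q$. Label each constraint point also by the labels of its images. Labelled instances are then the systems of one fixed finite shape.

The two numbers in Definition 1.1 count homomorphisms to two fixed templates $H',H''$ of that shape. Their sorts consist of the admissible points and the admissible triples of points of $H$, respectively. By Lemmas 3.1 and 3.2, $H$ is balanced exactly if the $2$-reduced form of $H'-H''$ is zero. ∎

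It remains to prove that balanced templates are tractable.

## 4 Decomposition of Uniform Systems

### 4.1 Uniform and Homogeneous Systems

**Definition 4.1.** A system $\Psi$ with sorts of size at most $d$ is *uniform* if it is consistent, has a solution, and satisfies the following. For every $k$, every $\Psi^k$-family $g$ on $\Psi$ with $g^2=1$, and every sort $x$, we have $g_z=1$ either for all $z\in\Psi^k_x$ or for none.

A system $C$ is *homogeneous* if there is a $(C\times C)$-family $h$ on $C$ with $h(u,v)u=v$ and $h(u,u)=1$.

Direct factors of uniform systems are uniform, and products of homogeneous systems are homogeneous.

**Lemma 4.2.** *Let $\Psi$ be uniform, and let $O_x$ be the largest normal subgroup of odd order of $\mathrm{Aut}(\Psi)_x$. Then $g_zg_{z'}^{-1}\in O_x$ for every $\Psi^k$-family $g$ on $\Psi$ and all $z,z'\in\Psi_x^k$.*

*Proof.* Let $s$ be a solution of $\Psi^k$. The families with $g(s)=1$ form a normal subgroup. By uniformity it contains no involution, so it has odd order. By Lemma 2.2(4), evaluation at $z$ maps the group of all families onto $\mathrm{Aut}(\Psi)_x$. It therefore maps this subgroup into $O_x$. Hence $g_zg(s)_x^{-1}\in O_x$, and likewise for $z'$. ∎

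**Lemma 4.3.** *Let $C$ be homogeneous, and suppose the values of $h$ generate a group of odd order at each sort. Then, for any markings of $X$ and $C$, the number of homomorphisms $X\to C$ is zero or odd.*

*Proof.* Consider the $X$-families with values in these groups that are trivial on the marked points. They form a group of odd order, which acts on the homomorphisms. The action is transitive, since $h(\varphi,\psi)$ maps $\varphi$ to $\psi$. ∎

**Standing assumption.** Until the end of Section 5, $\Psi$ is uniform, has a sort with at least two points, and has no homogeneous direct factor other than the one-point system.

### 4.2 Translations

A *stage* is a power $Z=\Psi^k$. We work over $Z$ and write $\Psi$ also for $Z\times\Psi$. At a *later stage* $Z\times\Psi^n$, the new coordinates are sections of $\Psi$, which we call *parameters*. Objects keep their names when they are pulled back to a later stage.

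A *translation* of a system $P$ over $Z$ is an endomorphism $u\mapsto\sigma_1(u,y)$. Here $Y$ is a system over $Z$ with a section $y$, $\sigma$ is an automorphism of $P\times Y$ over $Z$, and $\sigma_1$ is its first component.

It helps to view $\sigma$ as a reversible circuit whose auxiliary registers are initialized to $y$. By using fresh registers, we see that translations are closed under composition. By swapping registers, we may read the result from any register of type $P$. Automorphisms and constant maps onto sections are translations. We write $t^\omega$ for the idempotent power of $t$.

**Lemma 4.4.** *An idempotent translation $e$ has a representation with $\sigma(k,y)=(k,y)$ for all $k$ in its image.*

*Proof.* Write $\sigma(u,y)=(eu,\ell u)$. Apply Lemma 2.1 over $Z$, with $J=B=eP$. It gives an $eP$-family $g$ on $Y$ with $g(k)y=\ell k$. Follow $\sigma$ by $(u,w)\mapsto(u,g(eu)^{-1}w)$. ∎

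We always use such a representation and write $\sigma(u,y)=(eu,\ell u)$. For a translation $t$, the *sandwich*
$$t^e(u)=(\sigma^{-1})_1(ete\,u,\ \ell u)$$
is a translation. It agrees with $et$ on the image of $e$. It is the identity on each fibre on which $et$ fixes that image pointwise.

Call an automorphism $\tau$ of $\Psi\times\Psi$ *irregular* if some partial map $\tau_1(\cdot,b)$, at some sort, is not injective. The swap is irregular. Fix an inclusion-minimal set $R$ of sorts such that some irregular automorphism is the identity outside $R$.

By minimality, this automorphism is non-trivial at every sort of $R$. Arrows are surjective, so no arrow enters $R$ from outside. Also by minimality, $R$ is connected by arrows.

An *$R$-component* of a system is a connected component of the graph formed by its points with sorts in $R$ and the arrows between them. A family that is the identity outside $R$ remains a family if we replace it by the identity on some $R$-components of its parameter system.

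**Lemma 4.5.** *Let $Z_0$ be an $R$-component of $Z$, and let $\alpha$ be an $R$-component of $Z\times\Psi$ that contains a section over $Z_0$. Every $R$-component above $Z_0$ at a later stage maps onto $Z_0$, and the pullback of $\alpha$ to it is connected. In particular, the fibre powers $\alpha^m$ are $R$-components of $Z\times\Psi^m$.*

*Proof.* Paths in $Z$ lift to later stages, because the arrows of $\Psi$ are surjective. Hence each point of the pullback is joined to the section, and the section is connected. ∎

**Lemma 4.6 (Stability).** *Let $t$ be a translation of $\Psi$ at a stage $Z$ that is injective on all fibres outside $R$. On each $R$-component of $Z$, it is injective on all fibres or on none.*

*Proof.* Suppose not. Then there is an arrow $c\to x$ within $R$, and a point $z\in Z_c$ with image $z'$, such that $t$ is injective at exactly one of $z,z'$. The map $\Psi_c\to\Psi_x$ is surjective, so $t$ is injective at $z'$ and not at $z$.

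Let $e=t^\omega$, with image $E$. Add a parameter $v$ and put $o=ev$. Consider the following automorphism of $\Psi^2\times Y^2$: apply $\sigma$ to both pairs of registers, swap the two $Y$-registers, and apply $\sigma^{-1}$ to both pairs. It fixes $(k,k',y,y)$ for all $k,k'\in E$, and it maps $(v,o,y,y)$ to $(o,v,y,y)$.

Cancel $Y^2$ by Lemma 2.1, with $B$ the current stage. We obtain a family $\tau$ on $\Psi^2$ that fixes $E\times E$ pointwise and maps $(v,o)$ to $(o,v)$. It is the identity wherever $e$ is.

Choose a point above $z$ at which $v\ne o$. There we have $\tau_1(v,o)=o=\tau_1(o,o)$. Evaluate $\tau$ at a pseudo-solution through this point. The result is an irregular automorphism that is the identity outside $R\setminus\{x\}$. This contradicts the choice of $R$. ∎

### 4.3 Pieces

A *piece* consists of a stage $Z$, an $R$-component $Z_0$ of $Z$, an idempotent translation $e$ of $\Psi$ that is the identity outside $R$, and a section $o$ with $eo=o$. Let $\alpha$ be the $R$-component that contains $o$ over $Z_0$. We require that the system $C=\alpha\cap e^{-1}(o)$ over $Z_0$ has a fibre with at least two points.

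Pieces arise in the following way.

> (∗) Let $t$ be a translation that is the identity outside $R$. Suppose it maps an $R$-component $\beta$ into itself, where $\beta$ contains a section over $Z_0$. Then every non-singleton kernel class of $t^\omega$ on a fibre of $\beta$ is a fibre of $C$ for some piece.

To see this, add a parameter $v$, put $o=t^\omega v$, and choose the $R$-component containing a point at which $v$ lies in the given class. By Lemma 4.5, the pullback of $\beta$ is the new $\alpha$.

**Lemma 4.7.** *A piece exists.*

*Proof.* Let $\tau$ be the irregular automorphism that defines $R$. Take parameters $b,v$, and put $e=\tau_1(\cdot,b)^\omega$ and $o=ev$. Let $Z_0$ be the $R$-component of a point at which $v\neq o$. Let $\alpha$ and $\alpha'$ be the $R$-components containing $o$ and $v$ over $Z_0$. If $\alpha=\alpha'$, we have a piece.

Otherwise, put $t=(\sigma^{-1})_1(\cdot,\ell v)$. It is the identity outside $R$, and it maps $o$ to $v$. So $e$ maps $\alpha'$ into $\alpha$, and $t$ maps $\alpha$ into $\alpha'$. If one of the two compositions is not injective on its component, then (∗) gives a piece.

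In the remaining case, $e\colon\alpha'\to\alpha$ is an isomorphism. Exchanging $\alpha$ and $\alpha'$ along it defines a family of order 2. Add a parameter $w$, and apply this exchange only when $w\in\alpha$. The resulting family is non-trivial for $w=o$ and trivial for $w=v$. This contradicts uniformity. ∎

**Lemma 4.8 (Splitting).** *For every piece, put $A=e\alpha$. There is an isomorphism $\alpha\cong A\times C$ over $Z_0$ under which the arrows leaving $R$ depend only on the $A$-coordinate.*

*Proof.* Let $E$ be the image of $e$. For a parameter $v$, put $t_v=(\sigma^{-1})_1(\cdot,\ell v)$ and $\gamma_v=(t_v)^e$. The translation $\gamma_v$ is the identity outside $R$, and also for $v=o$. By Lemma 4.6, it is bijective for all $v\in\alpha$. On $E$ it agrees with $et_v$. Redefine $\gamma_v$ as the identity for $v\notin\alpha$, so that $\gamma$ is a family.

For a parameter $k\in E$, that is, the image under $e$ of a parameter, define
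$$c_k(v)=(\sigma^{-1})_1(\gamma_v^{-1}k,\ \ell v).$$
This is a translation in $v$. Indeed, start with registers $(v,k,y)$, apply $\gamma_v^{-1}$ to the second, then $\sigma$ to the first and third, and then $\sigma^{-1}$ to the second and third. Outside $R$, the map $c_k$ is constant with value $k$.

Let $k\in A$ and $v\in\alpha$ lie over the same point of $Z_0$. We have $c_k(v)\in\alpha$, because $\alpha^2$ is connected and $c_o(o)=o$. Moreover,
$$ec_k(v)=\gamma_v\gamma_v^{-1}k=k.$$
If $ev=k$, then $\gamma_vk=e(\sigma^{-1})_1(ev,\ell v)=k$, and so $c_k(v)=v$. Thus $c_k$ retracts the fibre of $\alpha$ onto $F_k=\alpha\cap e^{-1}(k)$.

Take two parameters $k,k'$, and choose $n$ such that $c=c_k^n$ is idempotent. The sandwich $(c_{k'}c_k^{n-1})^c$ is the identity outside $R$, and also where $k=k'$. By Lemma 4.6, it is bijective for all $k,k'\in A$. The set $F_k$ lies in the image of $c$ and is fixed pointwise by $c_k$. Hence $c_{k'}\colon F_k\to F_{k'}$ is injective. By symmetry, it is bijective.

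Therefore $(k,v)\mapsto c_k(v)$ is an isomorphism $A\times C\to\alpha$. Outside $R$ it returns $k$. ∎

Fix a piece and a point $z_*\in Z_0$ with $|C_{z_*}|\ge2$, chosen so that this number is as small as possible. At a later stage, $Z_0$ is replaced by an $R$-component above it. By adding parameters, we may assume that every point of $C_{z_*}$ lies on a section of $C$.

Translations and families on $C$ *extend* to $\Psi$: they act on the $C$-coordinate of $\alpha$ and trivially elsewhere. Auxiliary registers get one-point fibres outside $Z_0$. A parameter in $A$ or $C$ is replaced by a parameter in $\Psi$, and the action is trivial when that parameter is not in $\alpha$.

**Lemma 4.9.** *At every later stage, a translation $f$ of $C$ is bijective on all fibres or on none. In the second case, $f^\omega$ is constant on all fibres. In particular, every fibre of $C$ has at least two points.*

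*Proof.* The first claim is Lemma 4.6 for the extension of $f$. Applied to a constant translation, it gives the last claim.

In the second case, consider a point above $z_*$. If $f^\omega$ were not constant there, (∗) would give a piece with a smaller non-singleton fibre. So it is constant there.

Represent $f^\omega$ as in Lemma 4.4 and put $o'=f^\omega o$. The translation $u\mapsto(\sigma^{-1})_1(o',\ell u)$ is the identity at that point, so it is bijective on all fibres. But it maps the whole image of $f^\omega$ to $o'$. Hence this image is a single point in every fibre. ∎

**Lemma 4.10.** *At every later stage, let $g$ be a $C$-family on $C$ and let $c$ be a section. Then the translation $\lambda(v)=g(v)c$ is bijective on no fibre.*

*Proof.* Otherwise, $\lambda$ is bijective on all fibres. Then $h(u,v)=g(\lambda^{-1}v)\,g(\lambda^{-1}u)^{-1}$ shows that $C$ is homogeneous over $Z_0$. By Lemma 4.2, applied to the extension of $h$, the values of $h$ generate groups of odd order.

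By Lemma 4.3, $\hom(C/\theta,C)$ is odd for every congruence $\theta$. So (1) gives
$$|\mathrm{Aut}(C)|\equiv\sum_\theta\mu(0,\theta)=0\pmod2 .$$
Take an involution of $C$, non-trivial at some point of sort $x$. Extend it to $\Psi$, add a parameter $w$, and apply it only when $w\in\alpha$. By uniformity, $\alpha$ contains all points of $Z\times\Psi$ of sort $x$. Since $R$ is connected and paths lift, $\alpha$ contains all points with sorts in $R$.

Now restrict the splitting of Lemma 4.8 to the fibres over a solution of the stage. This exhibits a non-trivial homogeneous direct factor of $\Psi$, contrary to the standing assumption. ∎

For $z\in Z_0$, consider all maps on $C_z$ induced, at points above $z$, by translations of $C$ at later stages. They form a monoid. Let $\mathcal J_z$ be the ideal of its non-bijective elements.

Let $\nu_0$ be the total relation on $C_z$. For $i\ge1$, let $\nu_i$ be the equivalence relation generated by the images of the products of $i$ elements of $\mathcal J_z$. All maps in the monoid preserve $\nu_i$, and those in $\mathcal J_z$ map $\nu_i$ into $\nu_{i+1}$.

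Finally, let $N_z$ be the group generated by all $g(v)g(v')^{-1}$ with $v,v'\in C_z$. Here $g$ ranges over the $C$-families on $C$ at later stages, taken at points above $z$.

**Lemma 4.11.**

1. *The relation $\nu_i$ is equality for large $i$, and $\nu_1$ is not total.*
2. *The group $N_z$ has odd order, and its orbits lie inside $\nu_1$-classes.*
3. *For every $C$-family $g$ on $C$, the map $u\mapsto g(u)u$ is bijective.*

*Proof.* 1. A sufficiently long product in a finite semigroup has an idempotent factor. The idempotents of $\mathcal J_z$ are constant by Lemma 4.9, which proves the first claim. If $\nu_1$ were total, applying products of $i$ elements would give $\nu_i\subseteq\nu_{i+1}$ for all $i$. This contradicts the first claim.

2. The order is odd by Lemma 4.2. The points $g(v)c$ and $g(v')c$ lie in the image of one element of $\mathcal J_z$, by Lemma 4.10.

3. Suppose $g(u)u=g(u')u'$ and $u\mathrel{\nu_i}u'$. By Lemma 4.10,
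$$g(u')u\mathrel{\nu_{i+1}}g(u)u=g(u')u'.$$
Hence $u\mathrel{\nu_{i+1}}u'$. By induction and item 1, $u=u'$. ∎

Let $N$ be the group of automorphisms of $C$ over $Z_0$ that act on every fibre $C_z$ by an element of $N_z$. It has odd order, and it has at least two orbits on the sections of $C$.

### 4.4 Automorphisms of Powers of a Piece

Let $\Gamma_m$ be the group of automorphisms of $A\times C^m$ over $Z_0$ that fix all points $(k,c,\dots,c)$ and do not change images under the arrows leaving $R$. We use the following subgroups:

- $\Delta_0$ changes only the $A$-coordinate;
- $\Delta_j$, for $1\le j\le m$, changes only the $j$-th $C$-coordinate;
- $\Gamma'_m$ does not change the $A$-coordinate.

We write $\sigma_j$ for the $j$-th $C$-component of $\sigma\in\Gamma_m$.

**Lemma 4.12.** *For each $\sigma\in\Gamma_m$ there is a permutation $\pi$ such that*
$$\sigma_j(k,c_1,\dots,c_m)\in Nc_{\pi(j)}$$
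*for all sections $k,c_1,\dots,c_m$. The subgroup $\Gamma^0_m$ on which $\pi$ is the identity is normal and has odd order. The coordinate permutations form a complement to it. Every $\sigma\in\Gamma_m$ is uniquely a product $\gamma\sigma'$ with $\gamma\in\Delta_0$ and $\sigma'\in\Gamma'_m$.*

*Proof.* Fix $j$. Each partial map $c_i\mapsto\sigma_j(k,c_1,\dots,c_m)$ is a translation of $C$. Its parameters range over an $R$-component, by Lemma 4.5. So it is bijective for all parameters or for none.

If no $i$ gave a bijection, then $\sigma_j(k,\cdot)$ would be constant modulo $\nu_1$. This is impossible because $\sigma_j(k,c,\dots,c)=c$. Let $i=\pi(j)$ give a bijection. Then $\sigma_j=g(k,(c_l)_{l\ne i})\,c_i$ for a family $g$ with $g(k,c_i,\dots,c_i)c_i=c_i$. Changing the parameters $c_l$ to $c_i$ one at a time gives $\sigma_j\in Nc_i$. The same argument gives $\sigma_j\in N_zc_i$ on each fibre.

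Each $N_z$ has at least two orbits, and $\sigma$ is surjective. So $\pi$ is unique and is a permutation. Hence $\Gamma_m^0$ is the kernel of the action on tuples of $N_z$-orbits, and the coordinate permutations form a complement.

Let $\sigma\in\Gamma_m^0$ fix the first $j-1$ $C$-coordinates. Replacing $c_j$ by $\sigma_j(k,c_1,\dots,c_m)$ defines the unique $\tau\in\Delta_j$ for which $\sigma\tau^{-1}$ fixes the first $j$. Therefore $\Gamma_m^0=\Delta_0\Delta_m\cdots\Delta_1$ and $|\Gamma_m^0|=\prod_j|\Delta_j|$. This also gives the claimed factorization. It remains to show that no $\Delta_j$ contains an involution.

An element of $\Delta_0$ is a $C^m$-family on $A$ that is trivial on the diagonal. Let it act on the $A$-coordinate of $\alpha$, and trivially elsewhere. We get a family on $\Psi$ that is trivial at some point of each sort. By uniformity, it is not an involution.

An element of $\Delta_j$ with $j\geq1$ is an $(A\times C^{m-1})$-family $g$ on $C$ with $g(k,c,\dots,c)c=c$. Suppose $g^2=1$. Fix a section of $A\times C^{m-1}$, and let $s$ be the value of $g$ on it. The families that are trivial on this section form a normal subgroup, which has odd order by uniformity. By Sylow's theorem, $g=nsn^{-1}$ for some $n$ in this subgroup.

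For a fixed section $k$, the automorphism $s$ thus fixes $n(k,c,\dots,c)^{-1}c$ for every $c$. These points exhaust $C$ by Lemma 4.11(3). So $s=1$ and $g=1$. ∎

## 5 Gadgets and Hardness

A *gadget* for $\Psi$ at a stage $Z$ is a system $X$ over $Z$ with a homomorphism $\iota\colon Z\times\Psi\to X$ over $Z$ that satisfies the following condition. Every point of $X$ lies in the image of some homomorphism $Z\times\Psi^m\to X$ that agrees with $\iota$ on the diagonal copy of $Z\times\Psi$.

Gadgets are consistent. Quotients of gadgets are gadgets, and so are gluings that identify their copies of $Z\times\Psi$. A *retraction* is a homomorphism $f\colon X\to\Psi$ such that $f\iota$ is the projection.

**Theorem 5.1.** *Under the standing assumption, there is a gadget $X$ with two sections $p,q$ such that*

- *the number of retractions is odd, and*
- *the number of triples of retractions with $f_1q=f_2q$ and $f_2p=f_3p$ is even.*

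We work over the stage of the fixed piece. Let $X_m$ arise from $Z\times\Psi$ by replacing $\alpha$ with $A\times C^m$. Thus $X_1=Z\times\Psi$. For $m\ge1$, the diagonal defines $\iota\colon X_1\to X_m$, and the automorphisms of $X_m$ that fix $\iota$ form the group $\Gamma_m$.

The system $X_m$ is a gadget. To see this, map $(u_1,\dots,u_m)$ to $u_1$ if $u_1\notin\alpha$. Otherwise, keep the $A$-coordinate of $u_1$. As $j$-th $C$-coordinate, take that of $u_j$ if $u_j\in\alpha$, and that of $u_1$ if not.

A *marked gadget* is a gadget $X$ with two sections $p,q$. Over $Z_0$, both must lie in the $R$-component $X_\alpha$ that contains $\iota(\alpha)$. Homomorphisms of marked gadgets respect $\iota$, $p$, and $q$.

Let $k,k'$ be sections of $X_0$ that lie in $A$ over $Z_0$. Let $\Lambda=((c_1,c_1'),\dots,(c_m,c'_m))$ be a list of pairs of sections of $C$. We write $X_m[k,k',\Lambda]$ for $X_m$ marked by $p=(k,c_1,\dots,c_m)$ and $q=(k',c'_1,\dots,c'_m)$.

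For a marked gadget $X$, consider the homomorphisms $X_\alpha\to C$ over $Z_0$ whose composition with $\iota$ is the $C$-coordinate. Let $\chi_X(c,c')$ be the parity of the number of those that send $p,q$ to $c,c'$. For a list or set $\Lambda$ of pairs, let $\chi_X(\Lambda)$ be the product of these parities.

**Lemma 5.2.** *There are parities $\chi'_X(k,k')$, independent of $m\ge1$ and $\Lambda$, such that*
$$\hom(X,X_m[k,k',\Lambda])\equiv\chi'_X(k,k')\,\chi_X(\Lambda)\pmod2 .$$

*Proof.* A homomorphism to $X_m$ consists of a homomorphism $f_0$ to $X_0$ and $m$ homomorphisms from $f_0^{-1}(A)$ to $C$. The set $f_0^{-1}(A)$ is a union of $R$-components, one of which is $X_\alpha$. This component contributes $\chi_X(\Lambda)$. The others contain no marks. Each contributes a factor $n^m\equiv n$, where $n$ counts its homomorphisms to $C$. Sum over $f_0$. ∎

Let $k$ be the image of $o$ in $X_0$. Let $D$ be a non-empty set of pairs of sections of $C$. A *short list* for $D$ is a shortest list $\Lambda$ that meets the same $(N\times N)$-orbits as $D$ and satisfies $\chi_X(\Lambda)=\chi_X(D)$ for all marked gadgets $X$.

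**Lemma 5.3.** *Let $\Lambda$ be a short list of length $m$. Then $X_m[k,k,\Lambda]$ has an odd number of automorphisms. The number of $\sigma\in\Gamma_m$ that leave the $C$-coordinates of both marks unchanged is also odd.*

*Proof.* Let $\Sigma$ be the stabilizer of the two marks in $\Gamma'_m$. Suppose it contains an involution $\sigma'$. By Lemma 4.12 and Sylow's theorem, $\sigma'=n\pi n^{-1}$ for a coordinate permutation $\pi\neq1$ and some $n\in\Gamma_m^0\cap\Gamma_m'$.

Then $n^{-1}$ turns $\Lambda$ into a list $\Lambda'$ that is fixed by $\pi$, so $\Lambda'$ has a repeated entry. It meets the same orbits as $\Lambda$. Also $\chi_X(\Lambda')=\chi_X(\Lambda)$, because $n(k,\cdot)$ is an automorphism of $C^m$ that fixes the diagonal. Deleting the repetition contradicts shortness. Hence $|\Sigma|$ is odd.

By the factorization in Lemma 4.12, the second set in the statement is $\Delta_0\Sigma$. The automorphism group is the product of $\Sigma$ with the stabilizer of the marks in $\Delta_0$. Both have odd size. ∎

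*Proof of Theorem 5.1.* Choose two $N$-orbits $D_0,D_1$ of sections of $C$, and put
$$D=(D_0\times D_0)\cup(D_0\times D_1)\cup(D_1\times D_0).$$
Both orbits have odd size, so $|D|$ is odd. Let $\Lambda$ be a short list for $D$, of length $m$.

*Excluding the pairs outside $D$.* For a pair $b\notin D$, take a short list $\Lambda_b$ for $D\cup\{b\}$, of length $m'$. The marked gadgets $X_m[k,k,\Lambda]$ and $X_{m'}[k,k,\Lambda_b]$ are not isomorphic. Indeed, by Lemma 4.12, an isomorphism preserves the set of orbits that the list meets.

Take one of the two that is at least as large as the other. It has an odd number of injective homomorphisms to itself and none to the other. By (1), one of its quotients $X^b$ has homomorphism numbers of different parity to the two. Lemma 5.2 then gives
$$\chi'_{X^b}(k,k)=\chi_{X^b}(D)=1,\qquad\chi_{X^b}(b)=0.$$
Let $U$ be the set of pairs $(k_1,k_2)$ with $\chi'_{X^b}(k_1,k_2)=1$ for all $b\notin D$.

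*Making the total odd.* Consider the injective homomorphisms from $X_m[k,k,\Lambda]$ to $X_m[k_1,k_2,\Lambda]$. If one exists, it is an isomorphism, and then $(k_1,k_2)\in U$ by Lemma 5.2. By Lemma 5.3, their total number over all $(k_1,k_2)\in U$ is therefore odd.

By (1), some quotient $X^*$ of $X_m[k,k,\Lambda]$ has $\chi_{X^*}(D)=1$ and makes the set
$$U^*=\{(k_1,k_2)\in U:\chi'_{X^*}(k_1,k_2)=1\}$$
of odd size.

*Conclusion.* Glue $X^*$ and all $X^b$ along $\iota$, $p$, and $q$ to obtain $X$. Homomorphism numbers multiply under this gluing. So the number of retractions that send $p,q$ to $(k_1,c),(k_2,c')$ is odd exactly if $(k_1,k_2)\in U^*$ and $(c,c')\in D$. The total number of retractions is congruent to $|U^*||D|$, which is odd.

Regard $U^*$ and $D$ as bip-graphs, and let $B$ be the path with three edges. The number of triples is congruent to $\hom(B,U^*)\hom(B,D)$. Under a homomorphism $B\to D$, the preimage of $D_1$ is an independent set. Each independent set arises from an odd number of homomorphisms. The path $B$ has eight independent sets, so $\hom(B,D)$ is even. ∎

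## 6 Tractability of Balanced Templates

Let $H$ be balanced and fix $r$. Given a partially labelled instance $G$, let $\Phi$ be the largest subsystem of $G\times H$ that respects the pins. We regard it as a system whose sorts are the points of $G$. Its sorts have size at most $d$, and its solutions are the solutions of $G$.

Let $W$ be a 2-group acting on a subsystem $\Psi\subseteq\Phi$. Write $\mathrm{free}(\Psi,W)$ for the number of $W$-orbits of solutions with trivial stabilizer. The procedure $\mathrm{Count}(\Psi,W,j)$ computes this number modulo $2^j$, under the invariant $|W|2^j\le2^r$. We start with $\mathrm{Count}(\Phi,1,r)$.

### 6.1 The Algorithm

If $j=0$, return $0$. Otherwise, replace $\Psi$ by $\Psi^\circ$. If a sort is empty or $W$ acts unfaithfully, return $0$. Otherwise, choose a set $S$ of at most $r$ sorts on which $W$ acts faithfully. Write $W_x$ for the group induced on $\Psi_x$.

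Some recursive calls are made through the following operation:
$$\mathrm{Restart}(\Psi',W',j')=\sum_a\mathrm{Count}(\Psi'|a,\ W'_a,\ j').$$
Here $a$ ranges over representatives of the $W'$-orbits on $\prod_{x\in S}\Psi'_x$. The group $W'_a$ is the stabilizer of $a$, and $\Psi'|a$ is the largest subsystem that has only the points of $a$ in the sorts of $S$. Clearly $\mathrm{free}(\Psi',W')=\sum_a\mathrm{free}(\Psi'|a,W'_a)$.

The procedure applies the first of the following rules that is applicable.

**(R1)** *Some sort $x$ has no $W$-fixed point.* Add $x$ to $S$ and return $\mathrm{Restart}(\Psi,W,j)$.

**(R2)** *The group $W$ is not a Sylow 2-subgroup of $\mathrm{Aut}(\Psi)$.* Find $W^+\le\mathrm{Aut}(\Psi)$ that contains $W$ with index 2. Use the identity
$$\mathrm{free}(\Psi,W)=2\,\mathrm{free}(\Psi,W^+)+\sum_\tau\mathrm{free}(\Psi^\tau,C_W(\tau)).\tag2$$
Here $\tau$ ranges over representatives of the $W$-conjugacy classes of involutions in $W^+\setminus W$. The system $\Psi^\tau$ consists of the fixed points of $\tau$, and $C_W(\tau)$ is the centralizer. The terms are computed as follows:

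- the first by $\mathrm{Restart}(\Psi,W^+,j-1)$;
- those with $C_W(\tau)\ne W$ by $\mathrm{Restart}(\Psi^\tau,C_W(\tau),j)$;
- the others by $\mathrm{Count}(\Psi^\tau,W,j)$.

**(R3)** *There is a $\Psi$-family $g\ne1$ on $\Psi$ with $g^2=1$ such that $g_u$ is central in $W_x$, $g_{wu}=g_u$, and $g_uu=u$, for all $u\in\Psi_x$ and $w\in W$.* Return $\mathrm{Count}(\{u:g_u=1\},W,j)$.

**(R4)** Search for a family $h$ that shows $\Psi$ to be homogeneous and satisfies $h(wu,wv)=wh(u,v)w^{-1}$ for all $w\in W$. If there is none, return $0$. Otherwise, compute the number $n_Q$ of solutions of the fixed-point system $\Psi^Q$ for each subgroup $Q\le W$. Return $|W|^{-1}\sum_Q\mu(1,Q)\,n_Q$, where $\mu$ is the Möbius function of the subgroup lattice.

After (R2), the group $W$ is a Sylow subgroup. Then every automorphism whose components lie in the groups $W_x$ belongs to $W$, because these automorphisms form a 2-group containing $W$.

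**Lemma 6.1.** *Rules (R1)–(R3) are correct, and so is (R4) when $h$ is found. The algorithm runs in polynomial time.*

*Proof.* Rule (R1) is the identity for Restart.

For (2), take a solution with trivial $W$-stabilizer. Its $W^+$-stabilizer is trivial or is generated by an involution $\tau\notin W$. Conversely, suppose a solution of $\Psi^\tau$ has a non-trivial $W$-stabilizer. This 2-group is normalized by $\tau$, so it meets $C_W(\tau)$ non-trivially. These two facts give (2).

In (R3), every solution $s$ is fixed by $g(s)\in W$. So $g(s)=1$ if $s$ has trivial stabilizer.

The formula in (R4) is Möbius inversion. Equivariance of $h$ makes each $\Psi^Q$ homogeneous. Homogeneity is inherited by the largest consistent subsystem, and by the subsystem obtained from pinning one sort.

Suppose a consistent homogeneous system has a solution $s$. Evaluate $h(s,\cdot)$ at a pseudo-solution through a point $a$. This gives an automorphism that moves $s$ to a solution through $a$. So all points of one sort lie on equally many solutions.

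We therefore compute $n_Q$ as follows. Go through the sorts. For each, pass to the largest consistent subsystem, record the size of the sort, and pin the sort to any of its points. If some sort becomes empty, then $n_Q=0$. Otherwise, $n_Q$ is the product of the recorded sizes.

The searches in (R3) and (R4) are coset problems. So is the computation of the normalizer $M$ of $W$, with one problem for each automorphism of $W$. Rule (R2) applies exactly if $[M:W]$ is even. In that case, let $M_i$ be the subgroup that fixes the first $i$ sorts pointwise. Some factor $WM_{i-1}/WM_i$ has even order, and its size is bounded. A preimage of an involution in it has even order modulo $W$. A suitable power of this preimage generates $W^+$ together with $W$.

Every Restart makes a bounded number of calls and decreases $(j,|W|)$ lexicographically. So Restarts are nested to bounded depth. Consider a tree of calls with no Restart between them. Each step deletes a point, so the tree has linear depth.

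A call that does not return at once contains an $r$-tuple of points whose common stabilizer in $W$ is trivial. Two distinct children $\Psi^\tau,\Psi^{\tau'}$ share no such tuple, because $1\ne\tau\tau'\in W$. So the calls containing a given tuple lie on one path, and the tree has polynomial size. ∎

### 6.2 The Final Rule

It remains to show that, in (R4), the family $h$ exists whenever $\Psi$ has a solution.

**Lemma 6.2.** *Suppose a call reaches (R4) and $\Psi$ has a solution $s$. Then every $\Psi^k$-family with values in the groups $W_x$ is constant, and $\Psi$ is uniform.*

*Proof.* First let $k=1$. Suppose there is a non-constant family with values in the groups $W_x$. Then those with $g(s)=1$ form a non-trivial 2-group normalized by $W$. It contains an involution centralized by $W$.

Let $V$ be the $\mathbb F_2$-space of families with $g^2=1$ whose values are central in the groups $W_x$. We have shown that $V$ is larger than its subspace $V_0$ of constant families. The 2-group $W$ acts on $V/V_0$ by $g\mapsto g\circ w$, so it fixes a non-zero class. Hence there is $g\in V\setminus V_0$ with $g_{wu}=g_u\,\theta(w)$ and $\theta(w)\in V_0$ for all $w$.

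If $\theta(w)$ is non-trivial at some sort, then $w$ has no fixed point there, and (R1) applies. So $g_{wu}=g_u$ for all $w$. It follows that $\delta(u)=g_uu$ defines an automorphism with $\delta^2=1$ that commutes with $W$. Since $W$ is a Sylow subgroup, $\delta$ is a central element of $W$. But then $g\delta$ satisfies the conditions of (R3), a contradiction.

For general $k$, evaluate all coordinates but one at a pseudo-solution through prescribed points. The resulting $\Psi$-family is constant. So the given family is independent of each coordinate.

Finally, take a Sylow 2-subgroup that contains $W$ in the group of all $\Psi^k$-families. By Lemma 2.2(4), its values at a point of sort $x$ form a 2-subgroup of $\mathrm{Aut}(\Psi)_x$ that contains the Sylow subgroup $W_x$. So its values lie in the groups $W_x$, and it equals $W$. Every involution is therefore conjugate to a constant family, which gives uniformity. ∎

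**Lemma 6.3.** *In the situation of Lemma 6.2, $\Psi$ is homogeneous.*

*Proof.* Suppose not. Write $\Psi=\Psi_1\times\Psi_0$, where $\Psi_1$ is homogeneous and as large as possible. Then $\Psi_0$ satisfies the standing assumption. Identify it with $\{s_1\}\times\Psi_0$ for a solution $s_1$ of $\Psi_1$.

Let $Y$ be a gadget for $\Psi_0$. For $\Psi_0\subseteq\Phi'\subseteq\Phi$, let $n(\Phi')$ be the number of homomorphisms $f\colon Y\to\Phi'$ such that $f\iota$ is the projection to $\Psi_0$. We claim that
$$n(\Psi_0)\equiv n(\Phi)\pmod2.\tag3$$
By Lemmas 4.2 and 4.3, $n(\Psi)$ is an odd multiple of $n(\Psi_0)$. The recursion leads from $\Phi$ to $\Psi$ by four kinds of steps. We show that each step, applied to a system $\Phi'$, preserves the parity of $n$.

*Passing to $(\Phi')^\circ$.* The gadget $Y$ is consistent, so every $f$ maps into $(\Phi')^\circ$.

*Pinning a sort $x$.* Here $\Psi_0$ has only one point of sort $x$. So $Y$ has only one point of that sort, and $\iota$ pins it to the same value.

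*Passing to $(\Phi')^\tau$.* The involution $\tau$ fixes $\Psi_0$ pointwise, so it acts on the homomorphisms counted by $n(\Phi')$. The fixed ones are those into $(\Phi')^\tau$.

*Applying (R3) with a family $g$ and a group $W'$.* We show that every $f$ maps into $\{u:g_u=1\}$. Compose $g$ with $f$ and with one of the homomorphisms that cover $Y$. This gives a $\Psi_0^l$-family $g'$ on $\Phi'$, for some $l$. Its values lie in the groups $W'_x$, and it is trivial on the diagonal. It suffices to show that $g'(\xi)\in W'$ is trivial for every pseudo-solution $\xi$ of $\Psi_0^l$. There are two cases.

- A Restart occurs later on the path. The first one pins a set $S$ of sorts on which $W'$ acts faithfully. At these sorts, $\Psi_0^l$ consists of a single diagonal point. So $g'(\xi)$ is trivial on $S$, and hence trivial.
- No Restart occurs later. Then $W'=W$. Restrict the values of $g'$ to $\Psi$, and pull $g'$ back along $\Psi^l\to\Psi_0^l$. By Lemma 6.2, the result is constant, and hence trivial. The group $W$ acts faithfully on $\Psi$, so $g'(\xi)=1$.

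This proves (3).

A system over $G$ is also an instance for $H$. So $n(\Phi)$ is the number of solutions of the partially labelled instance $Y$, whose pins are given by $\iota$ and by the pins of $G$.

Apply (3) to the gadget $X$ of Theorem 5.1. Apply it also to the gadget formed from three copies of $X$, where all copies are glued along $\iota$, the first two along $q$, and the last two along $p$. Let $P$ and $Q$ be the images of $p$ and $q$. Then the instance $X$ has an odd number of solutions and an even number of triples as in Definition 1.1. This contradicts the assumption that $H$ is balanced. ∎

*Proof of Theorem 1.2.* Hardness is Lemma 2.5, and decidability is Lemma 3.3. Let $H$ be balanced, and consider a call that reaches (R4). If $\Psi$ has no solution, the call returns $0$ in either case. Otherwise, $\Psi$ is uniform and homogeneous by Lemmas 6.2 and 6.3.

The families $h$ that witness homogeneity form a coset of the group of families $g$ with $g(u,v)u=u$ and $g(u,u)=1$. By uniformity, this group contains no involution. So the number of witnesses is odd.

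The 2-group $W$ acts on the witnesses by $(w\cdot h)(u,v)=wh(w^{-1}u,w^{-1}v)w^{-1}$, and it therefore fixes one. Thus (R4) finds $h$, and Lemma 6.1 completes the proof. ∎

## 7 Weights in Finite Rings

*Proof of Corollary 1.4.* A finite commutative ring is a product of local rings, so we may assume that $\mathcal R$ is local. Let it have characteristic $2^s$ and a maximal ideal $\mathfrak m$ with $\mathfrak m^t=0$. Write the weights as $\varepsilon_i+m_i$, with $\varepsilon_i\in\{0,1\}$ and $m_i\in\mathfrak m$.

Let $P_G\in\mathbb Z[X_1,\dots,X_n]$ be the partition function of $G$ with weights $\varepsilon_i+X_i$. Write $[X^\beta]P_G$ for its coefficients. The value to be computed is
$$P_G(m)=\sum_{|\beta|<t}m^\beta\,[X^\beta]P_G .$$
The finitely many additive maps $\lambda\colon\mathcal R\to\mathbb Z/2^s$ separate the elements of $\mathcal R$. So it suffices to prove the dichotomy for each function $G\mapsto\lambda(P_G(m))$.

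By interpolation, there are finitely many points $a\in\mathbb N^n$, integers $c_{\beta,a}$, and a non-zero integer $\delta$ such that
$$\sum_ac_{\beta,a}Q(a)=\delta\,[X^\beta]Q$$
for all $|\beta|<t$ and all polynomials $Q$ of degree less than $t$. Let $2^u$ be the largest power of 2 that divides $\delta$, and put $M=u+s$. The terms of $P_G(2^MX)$ of degree at least $t$ are divisible by $2^{Mt}$. Hence
$$\sum_{\beta,a}\lambda(m^\beta)\,2^{M(t-1-|\beta|)}\,c_{\beta,a}\,P_G(2^Ma)\equiv\delta\,2^{M(t-1)}\,\lambda(P_G(m))\pmod{2^{Mt}} ,$$
where we take integer representatives of the values of $\lambda$.

Each $P_G(2^Ma)$ counts homomorphisms to a fixed template with multiplicities. So the left-hand side counts homomorphisms to a fixed quantum template. The right-hand side determines $\lambda(P_G(m))$ and is determined by it. Theorem 1.3 gives the dichotomy. ∎
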